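# Minimax rates for estimating covariance distances and covariance spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Couillet, Tiomoko, Zozor and Moisan estimated the Fisher, Bhattacharyya, Kullback–Leibler and Rényi distances between two $p\times p$ covariance matrices when both sample sizes exceed $p$. They asked what can be done with fewer samples. Let $n$ be the smaller sample size, let $p/n\to c$, and let the spectra lie in $[1/\kappa,1]$. We prove that all these distances have minimax error $p^{-\alpha(c,\kappa)+o(1)}$. The exponent is $1$ for $c\le1$ and an explicit ratio of elliptic integrals for $c>1$. We also prove that the minimax Wasserstein error for the whole population spectrum has order $\log(1+\sqrt{p/n})/\log p$, for all $n\ge1$ and $p\ge2$. Finally, for $\log^2p\lesssim n\le p$ we determine the one-sample minimax risk of every continuous linear spectral statistic up to logarithmic factors.

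## 1. Introduction

### 1.1 Setting

For $\kappa>1$, let $\mathcal C_\kappa$ be the set of real symmetric $p\times p$ matrices with spectrum in $[1/\kappa,1]$, and put $\rho=1-1/\kappa$. Other spectral bounds reduce to these by scaling. We consider two problems.

* **One sample.** We observe $n$ independent $N(0,\Sigma)$ vectors, and $\nu$ is the eigenvalue distribution of $\Sigma$.
* **Two samples.** We observe independent samples of sizes $n_1,n_2$ from $N(0,\Sigma_1)$ and $N(0,\Sigma_2)$. We put $n=\min(n_1,n_2)$, and $\nu$ is the eigenvalue distribution of $\Sigma_1^{-1}\Sigma_2$.

Let $\mathcal R_1(f)$ and $\mathcal R_2(f)$ be the minimax root mean square errors for estimating $\int f\,d\nu$ in these problems, with covariances ranging over $\mathcal C_\kappa$. Estimators may be randomized. The functions of main interest are

$$\log^2x,\qquad \frac{x-1-\log x}{2},\qquad f_t(x)=\frac{\log(t+(1-t)x)-(1-t)\log x}{2(1-t)},\qquad \log x. \tag{1}$$

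Per dimension, they give the squared Fisher distance, the Kullback–Leibler divergence, the Rényi divergence of order $t\in(0,1)$, and the log-determinant. The Bhattacharyya distance corresponds to $f_{1/2}/2$.

Several upper bounds also hold in the *fourth-moment model* of [1]. There the observations are i.i.d. copies of $\Sigma^{1/2}z$, where $z$ has independent centred coordinates with variance one and uniformly bounded fourth moments.

### 1.2 Previous results

**Distances and other functionals.** Couillet et al. [1] give consistent two-sample estimators when $p/n_1$ and $p/n_2$ have limits below $1$. They leave open the case $n<p$, and also the estimation of $p^{-1}\operatorname{tr}\Sigma^{-1}$ when $n<p$. Tiomoko and Couillet [2] proposed approximating $f$ by polynomials to relax this restriction.

In the one-sample problem, Cai, Liang and Zhou [3] study optimal estimation of the log-determinant for $p\le n$. For $p>n$ they show that the unnormalized log-determinant cannot be estimated consistently. Koltchinskii [4] treats smooth $f$ when the effective rank is $O(n)$. Deitmar [5] obtains the rate $n^{-1+\varepsilon}$ for $p/n\to c$, provided $f$ is holomorphic on a large enough domain. For $c>1$ that domain contains the origin, which excludes the functions (1).

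**The whole spectrum.** El Karoui [6] and Ledoit and Wolf [7] gave consistent estimators for $n\asymp p$. Kong and Valiant [8, Theorem 2] proved a finite-sample bound in the Wasserstein distance $W_1$. It gives $O(\log\log p/\log p)$ for $n\asymp p$, and $O(\log(p/n)/\log p)$ for $n\le p/\log p$. Their sample-size lower bound concerns a single moment of fixed order. For $n\ge p$ the sample eigenvalues achieve $O(\sqrt{p/n})$. Deitmar [5] suggests, on numerical evidence, that $1/\log n$ may be a barrier when $n\asymp p$.

Related problems in other observation models are studied in [9] (a matrix in additive noise) and in [10, 11] (quantum states, where optimal bounds were recently found). To my knowledge, the minimax rate was unknown both for the covariance spectrum and for the functionals (1) with $c>1$.

### 1.3 Results

Put $\alpha(c,\kappa)=1$ for $c\le1$. For $c>1$ put

$$\alpha(c,\kappa)=\int_\rho^1\frac{du}{\sqrt{u(u-\rho)(c-\rho u)}}\Bigg/\int_\rho^{\sqrt c}\frac{du}{\sqrt{u(u-\rho)(c-\rho u)}}\ \in(0,1).$$

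This function is continuous in $c$. For example, $\alpha(2,4)\approx0.63$.

Let $\mathcal H$ be the set of functions that are holomorphic on $\mathbb C\setminus(-\infty,0]$ and real on $(0,\infty)$. Call $f\in\mathcal H$ *singular* if $f'(x)\sim\gamma x^{-a}\log^b(1/x)$ as $x\to0$ in the slit plane, for some $\gamma\ne0$, $a>0$ and integer $b\ge0$. For each $f$ in (1), both $f(x)$ and $f(1/x)$ are singular.

**Theorem 1 (distances).** Fix $\kappa>1$, and let $p\to\infty$ with $p/n\to c\in(0,\infty)$. For each $f$ in (1),

$$\mathcal R_1(f)=p^{-\alpha(c,\kappa)+o(1)},\qquad \mathcal R_2(f)=p^{-\alpha(c,\kappa)+o(1)}.$$

Both upper bounds hold for every $f\in\mathcal H$, and in the fourth-moment model. The lower bound on $\mathcal R_1$ holds for every singular $f$, including $f(x)=1/x$.

Thus the distances can be estimated at a polynomial rate even when both sample covariance matrices are singular. The boundary $n=p$ met in [1] is exactly where the parametric exponent $1$ is lost.

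**Theorem 2 (the spectrum).** For all $p\ge2$ and $n\ge1$, in the one-sample problem,

$$\inf_{\hat\nu}\ \sup_{0\preceq\Sigma\preceq I}\mathbb E\,W_1(\hat\nu,\nu)\asymp\frac{\log(1+\sqrt{p/n})}{\log p},$$

with absolute constants. The same rate holds over $\mathcal C_\kappa$ in both the one-sample and two-sample problems, with constants depending only on $\kappa$.

For uniform measures on $p$ points, $W_1$ is the mean absolute difference of the sorted points. So accuracy $\varepsilon$ per eigenvalue takes $p^{1-\Theta(\varepsilon)}$ samples when $1/\log p\ll\varepsilon\ll1$, and $\Theta(p/(\varepsilon\log p)^2)$ samples when $\varepsilon\ll1/\log p$. The one-sample upper bound for $n\le p/\log p$ is already in [8].

To describe general $f$, write $\tilde f(\theta)=f(1-\theta)$. For a real polynomial $g=\sum g_j\theta^j$ and $h\in C[0,\rho]$, define

$$\|g\|_R^2=\sum_{j\ge1}g_j^2R^{2j},\qquad \mathcal K_R(h,\delta)=\inf_g\Big\{\max_{[0,\rho]}|h-g|+\delta\|g\|_R\Big\}.$$

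**Theorem 3 (every continuous functional).** Let $p\ge2$, $k=\lceil3\kappa\log p\rceil$, $k^2\le n\le p$ and $R=\sqrt{p/n}$. There is an absolute constant $C$ such that, for every $f\in C[1/\kappa,1]$,

$$\frac1{16k}\,\mathcal K_R(\tilde f,1/p)\le\mathcal R_1(f)\le Ck^{3/2}\,\mathcal K_R(\tilde f,1/p).$$

The last theorem shows where consistency ends. Let $E_K(h)$ be the error of best uniform approximation of $h$ by polynomials of degree at most $K$, on $[0,\rho]$ unless another interval is specified.

**Theorem 4 (limits of consistency).**

(a) Fix $\kappa$ and $f\in C[1/\kappa,1]$. Let $n=\lfloor p^\gamma\rfloor$, where $0<\gamma<1$ and $2/(1-\gamma)\notin\mathbb Z$. Then $\mathcal R_1(f)\to E_K(\tilde f)$ with $K=\lfloor2/(1-\gamma)\rfloor$.

(b) Let $p/n\to c\in(1,\infty)$ and $\kappa=\kappa_p\ge2$. For $f=\log$ or $f=f_t$, we have $\mathcal R_2(f)\to0$ if and only if $\kappa_p=o(\log^2p)$.

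These results concern statistical accuracy. The estimators use the spectral bounds and are built from U-statistics of degree $O(\log p)$. We make no claim about running time.

### 1.4 Methods

Pairing polynomial approximation with moment-matching priors is a standard strategy [12, 13, 14], and its dual form is developed in [15]. Unbiased cycle statistics for spectral moments appear in [8]. Likelihood ratios for one randomly oriented spike are familiar from sphericity testing [16].

We add three ingredients. The first is a variance bound with the exact exponential dependence on the degree (Section 2). The second is a lower bound with the same dependence, obtained by changing one eigenvalue at a time (Section 3). The third is a reduction from two samples to one that preserves the exponent (Section 6).

Throughout, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the $L^2$ norm. We write $(n)_r=n(n-1)\cdots(n-r+1)$, and $\operatorname{Av}$ for the average over tuples of distinct sample indices. The $T_j$ are the Chebyshev polynomials, and $\mathcal E_M$ is the open ellipse with foci $\pm1$ and sum of semiaxes $M$. Recall that $|T_j|\le M^j$ on $\mathcal E_M$.

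## 2. Unbiased estimation of polynomials

In this section $x_1,\dots,x_n$ are i.i.d. copies of $Az$, where $A\in\mathbb R^{p\times N}$, $N\le2p$ and $AA^{\mathsf T}=\Sigma$. The coordinates of $z$ are independent and centred, with variance one and fourth moments at most $2+\beta$, where $\beta\ge1$. Gaussian data have $\beta=1$.

Put $Y_i=x_ix_i^{\mathsf T}-\Sigma$. For complex matrices $B_j$ define

$$U_r(B_1,\dots,B_r)=\operatorname{Av}\operatorname{tr}(B_1Y_{i_1}\cdots B_rY_{i_r}).$$

These statistics are centred, and those of different orders $r$ are orthogonal.

**Lemma 5.** For $1\le r\le n$,

$$\mathbb E|U_r|^2\le2\beta r\,\frac{(p+2\beta r)^r}{(n)_r}\prod_{j=1}^r\|\Sigma^{1/2}B_j\Sigma^{1/2}\|^2.$$

We use the following theorem of Mingo and Speicher [17]. Place $N\times N$ matrices on the oriented edges of a connected multigraph without bridges. Sum the product of the corresponding matrix entries over all labellings of the vertices by $1,\dots,N$. The modulus of this sum is at most $N$ times the product of the operator norms.

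*Proof.* By homogeneity, assume $\|\Sigma^{1/2}B_j\Sigma^{1/2}\|\le1$. Then $D_j=A^{\mathsf T}B_jA$ is a contraction of rank at most $p$. Put $W_i=z_iz_i^{\mathsf T}-I$ and $\Phi_\pi=\operatorname{tr}(D_1W_{\pi(1)}\cdots D_rW_{\pi(r)})$ for $\pi\in S_r$. Terms of $U_r$ with different index sets are orthogonal, so

$$(n)_r\,\mathbb E|U_r|^2=\frac1{r!}\,\mathbb E\Big|\sum_\pi\Phi_\pi\Big|^2=\sum_\pi\mathbb E\,\Phi_{\rm id}\overline{\Phi_\pi}.\tag{2}$$

The entries $W_{ab}$ with $a\le b$ are centred and uncorrelated. The middle expression is therefore a nonnegative combination of products of their variances. So we may assume that every fourth moment equals $3+\tau$, where $\tau=\beta-1$. Then

$$\mathbb E\,W_{ab}W_{a'b'}=(\delta_{aa'}\delta_{bb'}+\delta_{ab'}\delta_{ba'})\big(1+\tfrac\tau2\delta_{ab}\big).\tag{3}$$

Represent the two indices of each $W_l$ by a pair of vertices. The matrices $D_j$ in $\Phi_{\rm id}$ form a perfect matching $M_0$ of these $2r$ vertices. Together with the $r$ pairs, $M_0$ forms a single alternating cycle.

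Choose $\pi$ and, for each $l$, one of the two terms in the first factor of (3). This identifies the vertices of the second trace with those of the first, and so produces a second matching $M$. Each $M$ arises at most $2r$ times, because an automorphism of the alternating cycle that preserves the two edge types is determined by the image of one vertex. Let $\ell=\ell(M)$ be the number of cycles of $M_0\cup M$.

Now expand the second factors in (3). We get a sum over $S\subset\{1,\dots,r\}$, with weight $(\tau/2)^{|S|}$, in which the two vertices of each pair in $S$ are merged. All degrees are even, so the resulting graph has no bridges. A component with a merged vertex contributes at most $N\le2p$, by [17]. Any other component is the trace of a contraction of rank at most $p$, and contributes at most $p$. Hence the term indexed by $S$ has modulus at most $\tau^{|S|}p^{\#\text{components}}$.

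The $r$ pairs connect the $\ell$ cycles of $M_0\cup M$. Choose a spanning tree $\mathcal T$ consisting of $\ell-1$ pairs. There are at most $\ell-|S\cap\mathcal T|$ components, so the sum over $S$ is at most

$$p^\ell(1+\tau/p)^{\ell-1}\beta^{r-\ell+1}\le\beta^{r+1}\Big(\frac{p+\tau}{\beta}\Big)^\ell.$$

Finally, $\sum_Mx^{\ell(M)}=x(x+2)\cdots(x+2r-2)$, where $M$ ranges over all perfect matchings. For positive integers $x$ this is Wick's formula for the $r$th moment of a $\chi^2_x$ variable, and both sides are polynomials in $x$. Thus (2) is at most $2r\beta\prod_{j<r}(p+\tau+2\beta j)\le2r\beta(p+2\beta r)^r$. ∎

For a polynomial $g=\sum_{j\le k}g_j\theta^j$, define

$$\hat g=g_0+\frac1p\sum_{j=1}^kg_j\operatorname{Av}\operatorname{tr}\prod_{l=1}^j(I-x_{i_l}x_{i_l}^{\mathsf T}).$$

**Proposition 6.** Let $0\prec\Sigma\preceq I$, $k^2\le n\le p$ and $R=\sqrt{p/n}$. Then

$$\big\|\hat g-p^{-1}\operatorname{tr}g(I-\Sigma)\big\|_2\le C_\beta\,k^{3/2}\,\|g\|_R/p.$$

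*Proof.* Put $\Theta=I-\Sigma$ and $G=(uI-\Theta)^{-1}$. Substitute $I-x_ix_i^{\mathsf T}=\Theta-Y_i$ in the $j$th average. The terms with $r$ factors $Y$ sum to

$$(-1)^r\sum_{a_0+\dots+a_r=j-r}\operatorname{Av}\operatorname{tr}(\Theta^{a_0}Y_{i_1}\Theta^{a_1}\cdots Y_{i_r}\Theta^{a_r}).$$

This is $(-1)^r$ times the coefficient of $u^{-j-1}$ in $U_r(G^2,G,\dots,G)$. By cyclic symmetry, $U_r(G^2,G,\dots,G)=-r^{-1}\partial_uU_r(G,\dots,G)$. Integration by parts gives

$$p\hat g-\operatorname{tr}g(\Theta)=\sum_{r=1}^k\frac{(-1)^r}{2\pi i\,r}\oint_{|u|=R}g'(u)\,U_r(G,\dots,G)\,du.$$

Since $R\ge1$, on the contour we have

$$\|\Sigma^{1/2}G\Sigma^{1/2}\|\le\sup_{0\le\theta<1}\frac{1-\theta}{R-\theta}=\frac1R.$$

For $r^2\le n\le p$ we have $(n)_r\ge n^r/2$ and $(p+2\beta r)^r\le e^{2\beta}p^r$. Lemma 5 therefore gives $\mathbb E|U_r(G,\dots,G)|^2\le4\beta e^{2\beta}r$. By Cauchy–Schwarz and Parseval, $\frac1{2\pi}\oint|g'|\,|du|\le k\|g\|_R$. Minkowski's inequality and orthogonality in $r$ now give

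$$\mathbb E|p\hat g-\operatorname{tr}g(\Theta)|^2\le4\beta e^{2\beta}k^2\|g\|_R^2\sum_{r\le k}\frac1r.\qquad∎$$

## 3. A lower bound by changing one eigenvalue at a time

**Lemma 7.** Let $0<d<1$, $h\in C[0,d]$ and $F(\Sigma)=p^{-1}\operatorname{tr}h(I-\Sigma)$. Suppose an estimator $\hat F$ based on $n$ Gaussian observations has $L^1$ error at most $\eta_1$ and $L^2$ error at most $\eta_2$ whenever $(1-d)I\preceq\Sigma\preceq I$.

Let $\mu=\pi_1-\pi_0$ be a difference of probability measures on $[0,d]$, with moments $\mu_j$. For $1\le m\le p$ put

$$q=p-m+1,\qquad w_j=\prod_{i=0}^{j-1}\frac{n+2i}{q+2i},\qquad\chi^2=\sum_{j\ge1}w_j\mu_j^2.$$

Then

$$\frac mp\Big|\int h\,d\mu\Big|\le2\eta_1+m\chi\eta_2.$$

*Proof.* We first work in $\mathbb R^q$. For a unit vector $v$, let $L_{\theta,v}$ be the likelihood ratio of $N(0,I-\theta vv^{\mathsf T})^{\otimes n}$ to $N(0,I)^{\otimes n}$. Under the latter law, a Gaussian integral gives

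$$\mathbb E\,L_{\theta,v}L_{\theta',v'}=(1-\theta\theta'\langle v,v'\rangle^2)^{-n/2}=\sum_{j\ge0}(\theta\theta')^j\langle v,v'\rangle^{2j}\prod_{i<j}\frac{n+2i}{2+2i}.$$

For independent uniform unit vectors, $\mathbb E\langle v,v'\rangle^{2j}=\prod_{i<j}\frac{1+2i}{q+2i}$. Let $\bar L_a$ be the average of $L_{\theta,v}$ over uniform $v$ and $\theta\sim\pi_a$. It follows that

$$\mathbb E(\bar L_1-\bar L_0)^2\le\chi^2.\tag{4}$$

Now take a uniformly random orthonormal family $v_1,\dots,v_m$ in $\mathbb R^p$, and put $\Sigma=I-\sum_{i\le m}\theta_iv_iv_i^{\mathsf T}$. Under the $l$th prior, the $\theta_i$ are independent of each other and of the vectors, with law $\pi_1$ for $i\le l$ and law $\pi_0$ for $i>l$. Let $e_l$ be the mean of $\hat F$ under this prior. The means of $F$ under the first and last priors differ by $\frac mp\int h\,d\mu$, so

$$|e_m-e_0|\ge\frac mp\Big|\int h\,d\mu\Big|-2\eta_1.$$

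To compare $e_l$ with $e_{l-1}$, condition on $(\theta_i,v_i)_{i\ne l}$, which has the same law under both priors. Put $\Sigma'=I-\sum_{i\ne l}\theta_iv_iv_i^{\mathsf T}$. The vector $v_l$ is uniform on the unit sphere of a $q$-dimensional subspace on which $\Sigma'$ is the identity. Relative to $N(0,\Sigma')^{\otimes n}$, the two conditional laws of the data thus have densities $\bar L_1$ and $\bar L_0$, evaluated at the projections of the data onto that subspace.

Both densities have mean one, so the conditional means of $\hat F$ differ by

$$\mathbb E_{\Sigma'}\big[(\hat F-F(\Sigma'))(\bar L_1-\bar L_0)\big].$$

The matrix $\Sigma'$ belongs to the parameter set. By Cauchy–Schwarz and (4), $|e_l-e_{l-1}|\le\eta_2\chi$. Sum over $l$. ∎

We will use two facts with this lemma. First, $|\mu_j|\le d^j$. Second, by Hahn–Banach duality, for every $K$ there are probability measures $\pi_0,\pi_1$ on $[0,d]$ with

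$$\mu_1=\dots=\mu_K=0,\qquad\int h\,d\mu=2E_K(h;[0,d]).\tag{5}$$

## 4. Proof of Theorem 3

The hypotheses give $k\ge\max(3,\kappa)$, $\kappa\le p$ and $\sum_{j>k}\rho^j\le\kappa\rho^k\le p^{-2}$.

**Upper bound.** Let $g$ be any polynomial. Truncating it at degree $k$ does not increase $\|g\|_R$, and changes its values on $[0,\rho]$ by at most $\|g\|_R/p^2$. Proposition 6, applied to the truncation, gives an estimator with error at most

$$\max_{[0,\rho]}|\tilde f-g|+C_\beta k^{3/2}\|g\|_R/p.$$

Take the infimum over $g$. This argument is valid throughout the model of Section 2.

**Lower bound.** The map $h\mapsto\mathcal K_R(h,1/p)$ is a seminorm on $C[0,\rho]$. It is at most $\max|h|$, and on polynomials it is at most $\|h\|_R/p$. By the Hahn–Banach and Riesz theorems, there is a signed measure $\mu$ of total variation at most $1$ with

$$\int\tilde f\,d\mu=\mathcal K_R(\tilde f,1/p),\qquad\mu_0=0,\qquad\sum_{j\ge1}\mu_j^2R^{-2j}\le p^{-2}.$$

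Adding a common atom to its positive and negative parts writes $\mu$ as a difference of probability measures.

Apply Lemma 7 with $d=\rho$ and $m=\lfloor p/k\rfloor$, so that $q\ge p(1-1/k)$. For $j\le k$,

$$w_j\le\Big(\frac{n+2k}q\Big)^j\le R^{-2j}(1+2/k)^k(1-1/k)^{-k}\le4e^2R^{-2j}.$$

For $j>k$ we have $w_j\le(p/q)^j\le\rho^{-j}$, and so $w_j\mu_j^2\le\rho^j$. Hence $\chi^2\le(4e^2+1)/p^2$ and $m\chi\le6$. Since we may take $\eta_1=\eta_2$, and $m/p\ge1/(2k)$, Lemma 7 gives $\mathcal K_R(\tilde f,1/p)\le16k\eta_2$. ∎

## 5. The exponent

**Proposition 8.** Fix $R>1$ and $\kappa>1$, and let $\alpha=\alpha(R^2,\kappa)$. For $f\in\mathcal H$, we have $\mathcal K_R(\tilde f,\delta)\le\delta^{\alpha-o(1)}$ as $\delta\to0$. If $f$ is singular, then $\mathcal K_R(\tilde f,\delta)=\delta^{\alpha+o(1)}$.

*Proof.* We use the classical conformal map of a disc onto an ellipse. The Schwarz–Christoffel integral

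$$S(u)=\int_\rho^u\frac{dv}{\sqrt{v(v-\rho)(R^2-\rho v)}}$$

maps the upper half-plane conformally onto a rectangle $(0,2A)\times(0,B)$. It sends $\rho,\ R^2/\rho,\ \infty,\ 0$ to $0,\ 2A,\ 2A+iB,\ iB$.

The inversion $u\mapsto R^2/\bar u$ exchanges $\rho$ with $R^2/\rho$, and $0$ with $\infty$. It therefore corresponds to reflection of the rectangle in its vertical midline. Thus $A=S(R)$, and the upper half of the disc $\{|u|<R\}$ is mapped onto $(0,A)\times(0,B)$.

By Schwarz reflection, $Z=\cosh(\pi S/B)$ extends to a conformal map of this disc onto $\mathcal E_M$, where $M=e^{\pi A/B}$. It is real and increasing on $(-R,R)$, and maps $[0,\rho]$ onto $[-1,1]$. Put

$$\psi(\zeta)=Z^{-1}\Big(\frac{\zeta+\zeta^{-1}}2\Big)\quad(1/M<|\zeta|<M),\qquad\zeta_1=e^{\pi S(1)/B}=M^\alpha.$$

Then $\psi$ maps the unit circle onto $[0,\rho]$. Also, $\psi(\zeta)\in[1,R)$ exactly when $\zeta$ or $1/\zeta$ lies in $[\zeta_1,M)$.

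Since $\tilde f$ is holomorphic off $[1,\infty)$, there is a Laurent expansion $\tilde f\circ\psi=\sum_{j\in\mathbb Z}a_j\zeta^j$ on $1/\zeta_1<|\zeta|<\zeta_1$. Its coefficients are real and satisfy $a_{-j}=a_j$. For each $0<\varepsilon<\alpha$ we have $|a_j|\le CM^{-(\alpha-\varepsilon)|j|}$.

*Upper bound.* Put $g=a_0+2\sum_{j=1}^ka_j\,T_j\circ Z$. Then

$$\max_{[0,\rho]}|\tilde f-g|\le CM^{-(\alpha-\varepsilon)k},\qquad\sup_{|u|<R}|g|\le CM^{(1-\alpha+\varepsilon)k}.$$

The Taylor polynomials of $g$ converge to it uniformly on $[0,\rho]$. By Parseval, their seminorms $\|\cdot\|_R$ are at most $\sup|g|$. Taking $k=\lceil\log(1/\delta)/\log M\rceil$ gives $\mathcal K_R(\tilde f,\delta)\le C\delta^{\alpha-\varepsilon}$.

*Lower bound.* Fix $1<M'<M$. The set $\psi(\{|\zeta|=M'\})$ is compact in the open disc, so on it every polynomial $g$ satisfies $|g-g(0)|\le C\|g\|_R$. For $k\ge1$, the $k$th Laurent coefficient of $g\circ\psi$ therefore has modulus at most $CM'^{-k}\|g\|_R$. Comparing coefficients on the unit circle,

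$$|a_k|\le\max_{[0,\rho]}|\tilde f-g|+CM'^{-k}\|g\|_R.$$

Hence $\mathcal K_R(\tilde f,\delta)\ge|a_k|$ for some $k=\log(1/\delta)/\log M'+O(1)$.

To estimate $a_k$ we use the transfer theorem of Flajolet and Odlyzko [18]. Suppose $\varphi$ is holomorphic on $\{|\zeta|<M\}\setminus[\zeta_1,M)$ and, as $\zeta\to\zeta_1$ there,

$$\varphi(\zeta)\sim\gamma'(1-\zeta/\zeta_1)^{-a}\log^b\frac1{1-\zeta/\zeta_1},\qquad a>0,\ \gamma'\ne0.$$

Then its $k$th Taylor coefficient is asymptotic to $\gamma'\zeta_1^{-k}k^{a-1}(\log k)^b/\Gamma(a)$.

Take $\varphi=\sum_{j\ge1}ja_j\zeta^j$. It differs from $\zeta(\tilde f\circ\psi)'$ by a function holomorphic on $|\zeta|>1/\zeta_1$, so it continues to the slit disc. It has the required asymptotic form because $f$ is singular, $\psi(\zeta_1)=1$ and $\psi'(\zeta_1)>0$. Thus $|a_k|=M^{-\alpha k+o(k)}$. Letting $M'\uparrow M$ finishes the proof. ∎

## 6. Two samples, and the proof of Theorem 1

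Pair the first $n$ observations $x_i^{(1)},x_i^{(2)}$ of the two samples. For $s\in[-1,1]$, the vectors

$$\sqrt{\tfrac{1+s}2}\,x_i^{(1)}+\sqrt{\tfrac{1-s}2}\,x_i^{(2)}$$

follow the model of Section 2 with $N=2p$, and their covariance lies in $\mathcal C_\kappa$. A one-sample estimator of the log-determinant therefore estimates

$$L(s)=\frac1p\log\det\Big(\frac{1+s}2\Sigma_1+\frac{1-s}2\Sigma_2\Big).$$

The next lemma recovers every $f\in\mathcal H$ from these values.

**Lemma 9.** Suppose a statistic $\hat g$ from Section 2 estimates each $L(s)$, $s\in[-1,1]$, with $L^2$ error at most $\delta<1$. Fix $0<\varepsilon<1$. There are an ellipse $\Gamma$ around $[-1,1]$ and a constant $C$, depending only on $\kappa$ and $\varepsilon$, with the following property. For every $f\in\mathcal H$, the integral $\int f\,d\nu$ can be estimated with $L^2$ error at most

$$C\delta^{1-\varepsilon}\max_\Gamma|H'|,\qquad\text{where }H(s)=f\Big(\frac{s+1}{s-1}\Big).$$

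*Proof.* Put $y=(\lambda-1)/(\lambda+1)$. Since $\nu$ is supported in $[1/\kappa,\kappa]$, we have $|y|\le y_0=(\kappa-1)/(\kappa+1)$ on its support. Moreover

$$\Lambda(s):=L(s)-L(0)=\int\log(1-sy)\,d\nu(\lambda).$$

Choose $\xi>1$ with $\overline{\mathcal E_\xi}\subset\{|s|<1/y_0\}$. On this ellipse $\Lambda$ is holomorphic and bounded in terms of $\kappa$. Its Chebyshev coefficients are therefore $O(\xi^{-j})$.

Each Chebyshev coefficient is an integral of $\Lambda$ over $[-1,1]$ against a measure of total variation at most $2$. It can thus be estimated with error at most $4\delta$. Let $\hat\Lambda$ be the estimated series, truncated at degree $k=\lceil\log(1/\delta)/\log\xi\rceil$. On $\Gamma=\partial\mathcal E_{\xi^\varepsilon}$,

$$\|\hat\Lambda(s)-\Lambda(s)\|_2\le C\delta\xi^{\varepsilon k}+C\xi^{-(1-\varepsilon)k}\le C\delta^{1-\varepsilon}.$$

The function $H$ is holomorphic outside $[-1,1]$, including at infinity. For $y\ne0$ the point $1/y$ lies outside $\Gamma$. Integration by parts and Cauchy's formula for the exterior give

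$$\frac1{2\pi i}\oint_\Gamma H'(s)\log(1-sy)\,ds=-\frac1{2\pi i}\oint_\Gamma\frac{H(s)}{s-1/y}\,ds=H(1/y)-H(\infty)=f(\lambda)-f(1).$$

The first and last expressions also agree when $y=0$. Hence

$$\int f\,d\nu=f(1)+\frac1{2\pi i}\oint_\Gamma H'(s)\Lambda(s)\,ds.$$

Replace $\Lambda$ by $\hat\Lambda$ and apply Minkowski's inequality. ∎

**Proof of Theorem 1.** Suppose first that $c>1$. The quantity $\mathcal K_R$ is monotone in $R$, and $\alpha$ is continuous in $c$. Theorem 3 and Proposition 8 therefore give both one-sample bounds. The upper bound holds throughout the model of Section 2.

Suppose next that $c\le1$. For the upper bound, discard observations so that the limiting ratio is $c'>1$, and let $c'\downarrow1$. For the lower bound, choose $s\in(1/\kappa,1)$ with $f'(s)\ne0$. The sample laws for $\Sigma=sI$ and $\Sigma=(s+1/p)I$ have Kullback–Leibler divergence $O(n/p)=O(1)$, while the two values of the functional differ by order $1/p$. Le Cam's two-point bound gives $\mathcal R_1(f)\gtrsim1/p$.

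For two samples, apply Lemma 9 to the one-sample estimator for $f=\log$, and let $\varepsilon\downarrow0$. This proves the upper bound.

For the lower bound, fix the covariance of the larger sample to be $I$. That sample then carries no information. What remains is the one-sample problem for $f(x)$ or for $f(1/x)$, and both functions are singular. ∎

## 7. Proof of Theorem 2

Put $\sigma=\sqrt{p/n}$. Constants in this section may depend on $\kappa$.

It suffices to prove the one-sample lower bound and the two-sample upper bound over $\mathcal C_\kappa$. Indeed, the lower bound passes to two samples as above, because inversion is bi-Lipschitz on $[1/\kappa,\kappa]$. The upper bound passes to one sample by simulating a first sample with covariance $I$. For the class $0\preceq\Sigma\preceq I$, note that it contains $\mathcal C_2$, and that adding independent Gaussian noise and rescaling replaces $\Sigma$ by $(\Sigma+I)/2\in\mathcal C_2$.

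### 7.1 Lower bound

Let $\eta$ be the worst-case risk of an estimator $\hat\nu$. Take $d\le\rho$, $h(\theta)=|\theta-d/2|$ and $m=\lceil p/2\rceil$, so that $q\ge p/2$.

Clip $\int h(1-\lambda)\,d\hat\nu(\lambda)$ to $[0,d]$. This estimator satisfies the hypotheses of Lemma 7 with $\eta_1=\eta$ and $\eta_2=d$. Bernstein's theorem states that $E_K(|x|;[-1,1])\ge b/K$ for an absolute constant $b>0$ and all $K\ge1$. With the priors (5), Lemma 7 gives

$$2\eta\ge d\Big(\frac b{2K}-p\chi\Big).\tag{6}$$

*Case $\sigma\le4$.* Take $d=\rho\sigma/8$. Since $w_j\le\max(1,n/q)^j\le(16/\sigma^2)^j$, we have $\chi^2\le\sum_{j>K}4^{-j}\le4^{-K}$. With $K=\lceil C\log p\rceil$ and $C$ large, (6) gives $\eta\gtrsim\sigma/\log p$.

*Case $\sigma>4$, $n\ge\sqrt p$ and $p$ large.* Take $d=\rho/2$ and $K=\lceil2\log p/\log(\sigma/2)\rceil$, so that $K\le n/2$. All factors of $w_j$ are at most $1$, and the first $K$ are at most $4/\sigma^2$. Hence $\chi\le(2/\sigma)^K\le p^{-2}$, and (6) gives $\eta\gtrsim\log\sigma/\log p$.

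In the remaining cases the claimed rate has constant order. They follow because the minimax risk is nonincreasing in $n$: increase $n$ to $\lceil\sqrt p\rceil$ if $p$ is large, and to $p$ otherwise.

### 7.2 Upper bound for $n\le C_0p$

Here $C_0$ is any fixed constant. Discard observations so that $n\le p$. The target rate then has order $\log(ep/n)/\log p$.

Put $k=\lfloor\log p/\log(ep/n)\rfloor$. If $k$ is bounded, any estimator supported in $[1/\kappa,\kappa]$ suffices. So assume $k$ is large. Then $k\le\log p$ and $k^2\le\sqrt p\le n$.

The polynomial $g=-\sum_{j=1}^k\theta^j/j$ approximates $\log(1-\theta)$ on $[0,\rho]$ within $\kappa\rho^k$. It satisfies $\|g\|_R\le2R^k\le2\sqrt p$ for $R=\sqrt{p/n}$. By Proposition 6, every $L(s)$ is estimated with error

$$\delta\le\kappa\rho^k+Ck^{3/2}p^{-1/2}\le Ce^{-k/C}.$$

Lemma 9, with $\varepsilon=1/2$ and $H(s)=s^{-j}$, then estimates $\int y^j\,d\nu$ with error at most $C^j\sqrt\delta$.

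Let $\hat\nu$ be a probability measure on $[1/\kappa,\kappa]$ whose first $J$ moments in the variable $y$ are closest to these estimates in Euclidean norm. By [8, Proposition 1], two probability measures on $[-1,1]$ whose first $J$ moments differ by $\Delta$ in Euclidean norm are within $C/J+C3^J\Delta$ in $W_1$. The map $\lambda\mapsto y$ is bi-Lipschitz on $[1/\kappa,\kappa]$, so

$$\mathbb E\,W_1(\hat\nu,\nu)\le C/J+C^J\sqrt\delta.$$

Taking $J$ to be a sufficiently small constant multiple of $k$ gives $O(1/k)$, as required.

### 7.3 Upper bound for $n\ge C_0p$

Write $\phi_\nu(t)=\int e^{it\lambda}d\nu(\lambda)$ and $[\phi]_T^2=\int_{-T}^T|\phi(t)|^2t^{-2}\,dt$.

**A smoothing inequality.** If $\nu$ and $\nu'$ are uniform measures on $p$ points, counted with multiplicity, then

$$W_1(\nu,\nu')\le C/T+p\,[\phi_\nu-\phi_{\nu'}]_T^2.\tag{7}$$

To prove this, let $D$ be the difference of the distribution functions, so that $W:=W_1(\nu,\nu')=\int|D|$. Since $D$ takes values in $p^{-1}\mathbb Z$, the set $\{D\ne0\}$ has measure at most $pW$.

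Let $J_T$ be the probability density proportional to $(\sin(Tx/4)/x)^4$. Its Fourier transform is supported in $[-T,T]$, and its first absolute moment is $C/T$. As $D$ has total variation at most $2$, we get $\int|D-D*J_T|\le C/T$. Plancherel's theorem gives $\int|D*J_T|^2\le[\phi_\nu-\phi_{\nu'}]_T^2$. Integrating over $\{D\neq0\}$ yields

$$W\le C/T+\sqrt{pW}\,[\phi_\nu-\phi_{\nu'}]_T,$$

and (7) follows from the arithmetic–geometric mean inequality.

**A pilot estimate.** Split the $n$ pairs of observations into two halves. Let $P_a\in\mathcal C_\kappa$ be nearest in operator norm to the $a$th sample covariance matrix of the first half. Put $\Delta=\max_a\|P_a-\Sigma_a\|$. The standard Gaussian covariance bound [19, Theorem 4.6.1] gives $\mathbb E\Delta^2\le C\sigma^2$, and shows that the event $\Omega=\{\Delta\le C\sigma\}$ has probability at least $1-4e^{-p}$.

Let $\nu^0$ be the eigenvalue distribution of $P_1^{-1}P_2$. By the Courant–Fischer formula, $W_1(\nu^0,\nu)\le C\Delta$. Let $\mathcal N$ be the set of uniform measures on $p$ points of $[1/\kappa,\kappa]$ within distance $C_1\sigma$ of $\nu^0$. Choose $C_1$ so that $\nu\in\mathcal N$ on $\Omega$.

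Our estimator will lie in $\mathcal N$, so $\Omega^c$ contributes at most $C\sigma e^{-p/2}$ to its risk. From now on we condition on the first half and assume that $\Omega$ holds.

**Expansion around the pilot.** Multiply the remaining observations by $P_1^{-1/2}$, which leaves $\nu$ unchanged. Their covariances become $I+H_1$ and $Q+H_2$. Here $Q=P_1^{-1/2}P_2P_1^{-1/2}$ is known and symmetric, $\|Q\|\le\kappa$, and $H=H_1\oplus H_2$ satisfies $\|H\|\le C\sigma$. For $C_0$ large,

$$(I+H_1)^{-1}(Q+H_2)=Q+V,\qquad V=\sum_{j\ge1}(-H_1)^jQ+\sum_{j\ge0}(-H_1)^jH_2.$$

Insert this series into the Dyson expansion

$$e^{it(Q+V)}=\sum_{l\ge0}(it)^l\int_{s_j\ge0,\ s_0+\dots+s_l=1}e^{its_0Q}Ve^{its_1Q}\cdots Ve^{its_lQ}\,ds.$$

The $l$th simplex has volume $1/l!$, and the exponentials on the right are unitary. Take traces and collect terms by their degree in $H$. We obtain

$$\phi_\nu(t)=\phi_{\nu^0}(t)+\frac1p\sum_{r\ge1}\Psi_r(t).$$

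Each $\Psi_r(t)$ is an integral of monomials $\operatorname{tr}(B_1H\cdots B_rH)$. The $B_j$ are known $2p\times2p$ contractions, each with one nonzero block, whose position selects $H_1$ or $H_2$. The integral is against a known complex measure of total variation at most $a_r(t)$, where

$$1+\sum_{r\ge1}a_r(t)x^r=\exp\Big(\frac{(\kappa+1)|t|\,x}{1-x}\Big).\tag{8}$$

In particular, all the series converge absolutely.

**Estimating the expansion.** Stack each transformed pair of observations into a vector $X_i\in\mathbb R^{2p}$. Estimate each monomial by

$$\operatorname{Av}\operatorname{tr}\prod_{l=1}^rB_l\big(X_{i_l}X_{i_l}^{\mathsf T}-(I\oplus Q)\big).$$

We have $X_iX_i^{\mathsf T}-(I\oplus Q)=H+Y_i$, with $Y_i$ as in Section 2. The error is therefore a sum of $2^r-1$ statistics $U_j$ with $1\le j\le r$. For $r\le p$, Lemma 5 in dimension $2p$ bounds the $L^2$ norm of each by $(C\sigma)^j\|H\|^{r-j}$. So the error is at most $(C_2\sigma)^r$.

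Enlarge $C_2$ so that $2\|H\|\le C_2\sigma$. Then fix $C_0$ so large that $C_2\sigma\le1/2$.

Define $\hat\phi(t)$ by estimating the terms with $r\le\lceil\log_2p\rceil$ and dropping the others. A dropped term satisfies $|\Psi_r|\le2p\,a_r\|H\|^r\le a_r(C_2\sigma)^r$. By (8),

$$\|\hat\phi(t)-\phi_\nu(t)\|_2\le\frac1p\sum_{r\ge1}a_r(t)(C_2\sigma)^r\le\frac{C_3\sigma|t|}p\,e^{C_3\sigma|t|}.$$

Take $T=\log p/(4C_3\sigma)$. Then $\mathbb E[\hat\phi-\phi_\nu]_T^2\le C\sigma p^{-3/2}\log p$.

Finally, let $\hat\nu\in\mathcal N$ minimize $[\hat\phi-\phi_{\hat\nu}]_T$. Since $\nu\in\mathcal N$, we have $[\phi_{\hat\nu}-\phi_\nu]_T\le2[\hat\phi-\phi_\nu]_T$. By (7),

$$\mathbb E\,W_1(\hat\nu,\nu)\le\frac{C\sigma}{\log p}+\frac{C\sigma\log p}{\sqrt p}\le\frac{C'\sigma}{\log p}.\qquad∎$$

## 8. Proof of Theorem 4

**(a)** Apply Proposition 6 to the best approximation of $\tilde f$ of degree $K$. The bias is at most $E_K(\tilde f)$, and the standard deviation is $O(p^{(1-\gamma)K/2-1})=o(1)$.

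For the lower bound, use the priors (5) with $d=\rho$ and $m=\lfloor(1-\varepsilon)p\rfloor$. For large $p$ the weights $w_j$ decrease in $j$, so

$$\chi^2\le\kappa w_{K+1}=O(p^{-(1-\gamma)(K+1)})=o(p^{-2}).$$

Lemma 7 gives $\liminf\mathcal R_1(f)\ge(1-\varepsilon)E_K(\tilde f)$. Let $\varepsilon\downarrow0$.

**(b)** Put $\xi=(\sqrt\kappa+1)/(\sqrt\kappa-1)$. On $[0,\rho]$ we have the Chebyshev expansion

$$\log(1-\theta)=\log\frac{\rho\xi}4-2\sum_{j\ge1}\frac{\xi^{-j}}j\,T_j(2\theta/\rho-1).\tag{9}$$

Its truncation $g$ at degree $k$ has uniform error at most $\sqrt\kappa/k$. Since $\rho\ge1/2$, it satisfies $\|g\|_R\le C^k$, where $R=\sqrt{p/n}$ and $C$ depends only on $c$.

Take $k=\lfloor\varepsilon\log p\rfloor$ with $\varepsilon$ small. If $\kappa=o(\log^2p)$, Proposition 6 estimates every $L(s)$ with error $o(1)$. This suffices, because

$$\int\log\lambda\,d\nu=L(-1)-L(1),\qquad\int\log(t+(1-t)\lambda)\,d\nu=L(2t-1)-L(1).$$

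Conversely, suppose $\kappa\ge\varepsilon\log^2p$ along a subsequence. The classes $\mathcal C_\kappa$ are nested, so we may assume equality. Fix the covariance of the larger sample to be $I$. This leaves a one-sample problem for a function $\gamma_0\log x+f_0(x)$, with fixed $\gamma_0\ne0$ and $f_0\in C[0,1]$.

Choose $m=\lfloor\varepsilon'p\rfloor$, with $\varepsilon'>0$ so small that $\lim n/q<1$. Use the priors (5) with $d=\rho$ and $K=\lceil C\log p\rceil$. For $C$ large, $\chi^2\le\kappa w_K\le p^{-2}$. By Lemma 7 and the Weierstrass theorem for $f_0$,

$$\mathcal R_2(f)\gtrsim E_K(\log(1-\theta))-o(1).$$

It remains to bound this approximation error from below. The de la Vallée Poussin operator has norm at most $3$ and fixes polynomials of degree at most $K$. It multiplies the $j$th Chebyshev coefficient by a number in $[0,1]$ that vanishes for $j\ge2K$. Apply it to (9) and evaluate at $\theta=\rho$, where all nonconstant terms have the same sign. This gives

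$$4E_K(\log(1-\theta))\ge2\sum_{j\ge2K}\frac{\xi^{-j}}j\ge\xi^{-4K}.$$

Since $K\log\xi=O(1)$, the risk stays bounded away from zero along the subsequence. ∎
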